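# Landau's equation of state for the XY model above four dimensions with application to Curie–Weiss tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m(\beta,h)$ be the magnetization of the nearest-neighbour XY model on $\mathbb Z^d$, $d\ge5$, and let $\beta_c$ be the point where the susceptibility diverges. Define $g(v)=Bv^3-A(\beta-\beta_c)v$. It is proved that, for suitable positive constants $A$ and $B$, $m(\beta,h)$ is asymptotic to the largest root of $g(v)=h$ as $(\beta,h)\to(\beta_c,0)$, on both sides of $\beta_c$. The singular part of the pressure is the Legendre transform of $G(v)=\int_0^vg$. It follows that the phase transition is continuous, that the magnetization has the mean-field exponents with convergent amplitudes, and that the specific heat has a finite jump. Critical block spins are shown to have quartic moderate deviations. The proof iterates a Stein identity on the circle and needs no small parameter.

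## 1. Introduction and main results

Let $W$ be the normalized total spin of a ferromagnet at its critical temperature. For the Curie–Weiss model, Chatterjee and Shao (2011) use an exchangeable pair with $E(W-W'|W)\approx g(W)$, where $g$ is cubic. They show that $g$ determines the limiting density, which is proportional to $e^{-c_0G}$ with $G'=g$. Up to scaling, $g$ is the equation of state: it gives the field needed to maintain a given magnetization.

A short-range model has no such regression identity, and it is not evident that its $g$ is cubic. Landau's theory predicts that it is, above four dimensions. This paper proves the prediction for the XY model, the basic lattice model with a continuous symmetry.

Let $d\ge5$, and place a spin $S_x=(\cos\theta_x,\sin\theta_x)$ at each $x\in\mathbb Z^d$. On a finite box the model has density proportional to
$$
\exp\Big(\beta\sum_{xy}S_x\cdot S_y+h\sum_x\cos\theta_x\Big),
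$$
where $xy$ runs over nearest-neighbour edges. For $\beta,h\ge0$, let $\langle\cdot\rangle_{\beta,h}$ be its limit as the box increases to $\mathbb Z^d$, and let $\psi(\beta,h)$ be the pressure. With $\mathbf e$ a unit lattice vector, set
$$
m(\beta,h)=\langle\cos\theta_0\rangle_{\beta,h},\qquad e(\beta,h)=d\langle S_0\cdot S_{\mathbf e}\rangle_{\beta,h},\qquad \chi(\beta)=\sum_x\langle\cos\theta_0\cos\theta_x\rangle_{\beta,0}.
$$
The critical point $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$ is positive and finite. Write $t=\beta-\beta_c$ and $e_c=e(\beta_c,0)$. Given $A,B>0$, let
$$
g_t(v)=Bv^3-Atv,\qquad G_t(v)=\int_0^vg_t(s)\,ds,
$$
and let $m_0(t,h)$ be the largest root of $g_t(v)=h$.

**Theorem 1.1.** *There exist $A,B\in(0,\infty)$, depending only on $d$, such that*
$$
\frac{m(\beta_c+t,h)}{m_0(t,h)}\to1\qquad\text{as }(t,h)\to(0,0),\ h>0 .
$$

No relation between $t$ and $h$ is assumed, so the theorem reaches the coexistence line. The next theorem identifies the free energy.

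**Theorem 1.2.** *With the same $A$ and $B$, there is a constant $C_0$ such that, as $(t,h)\to(0,0)$ with $h\ge0$,*
$$
\psi(\beta_c+t,h)=\psi(\beta_c,0)+e_ct+\tfrac12C_0t^2+\max_v\{hv-G_t(v)\}+o(t^2+h^{4/3}).
$$

We remark that $A$ and $B$ are defined through an infinite self-interacting walk at the critical point; see Lemmas 4.6 and 4.7. The method uses Ginibre's inequalities throughout, so it does not cover spins with three or more components. It gives no rate of convergence.

Section 2 applies the theorems to the tails of critical block spins, and Section 3 applies them to the phase transition. Section 4 develops the Stein identity and its limit theory. The main results are proved in Section 5.

## 2. Curie–Weiss tails at the critical temperature

Let $\Lambda$ be a cube with $n$ sites. Under $\langle\cdot\rangle_{\beta_c,0}$, put
$$
W=n^{-3/4}\sum_{x\in\Lambda}S_x .
$$
In the mean-field Ising model the corresponding variable has limiting density proportional to $e^{-w^4/12}$. Mean-field vector spins were treated with exchangeable pairs by Kirkpatrick and Meckes (2013) and Kirkpatrick and Nawaz (2016). On $\mathbb Z^d$ the typical fluctuations are Gaussian, by Fröhlich (1982). The quartic law appears in the tails.

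**Theorem 2.1.** *Suppose that $x_n/n^{1/4}\to0$ and $x_n/n^{1/4-1/(2d)}\to\infty$. Then $W/x_n$ satisfies the large deviation principle in $\mathbb R^2$ with speed $x_n^4$ and rate function $B|v|^4/4$. In particular,*
$$
\log P(|W|\ge x_n)\sim-Bx_n^4/4 .
$$

On a torus, $W$ is expected to converge in distribution to a quartic law. This is known for weakly coupled $|\varphi|^4$ models; see Michta, Park and Slade (2023) and Park (2025). We do not prove it for the XY model.

## 3. The phase transition and its amplitudes

Let $m^*(\beta)=\lim_{h\downarrow0}m(\beta,h)$ be the spontaneous magnetization.

**Theorem 3.1.** *As $t\downarrow0$ and $h\downarrow0$,*
$$
\chi(\beta_c-t)\sim\frac1{At},\qquad m(\beta_c,h)\sim(h/B)^{1/3},\qquad m^*(\beta_c+t)\sim(At/B)^{1/2}.
$$
*In particular, $m^*$ is continuous at $\beta_c$ and is positive exactly when $\beta>\beta_c$. As $t\to0$ from either side,*
$$
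e(\beta_c+t,0)=e_c+C_0t+\frac{A^2}{2B}\,t_++o(t).
$$

Thus the right and left derivatives of the energy at $\beta_c$ exist and differ by $A^2/(2B)$.

For the Ising model, the exponents $1$, $3$ and $1/2$ are due to Aizenman (1982) and Aizenman and Fernández (1986). Panis (2024) obtained the amplitude of the susceptibility, and Panis (2026) the mass in a field. These proofs rest on random currents and the switching lemma. Lohmann (2018) treated the magnetization of the weakly coupled scalar $\varphi^4_4$ model.

For two-component spins, Fröhlich (1982) proved Gaussianity and mean-field bounds on the high-temperature side. Brydges, Helmuth and Holmes (2021) and Duminil-Copin, Markar, Panis and Slade (2026) analyse the zero-field two-point function for $\beta\le\beta_c$ when a small parameter is present. We know of no earlier proof, for the nearest-neighbour XY model on $\mathbb Z^d$ with $d\ge3$, of continuity at $\beta_c$ or of the exponents $3$ and $1/2$.

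## 4. The Stein identity via random walks

The expansion in Section 4.1 is the Symanzik representation of Brydges, Fröhlich and Spencer (1982). The limit theorems in Sections 4.3 and 4.4 are new. Their role is parallel to that of the incipient infinite cluster in Panis (2024).

Constants $C,c$ depend only on $d$ and on their subscripts. Let $\Lambda_R=[-R,R]^d\cap\mathbb Z^d$ and $K(x)=(1+|x|)^{2-d}$. Then $K\in\ell^2$ and $K*K(x)\le C(1+|x|)^{4-d}$. We use three known facts.

**(F1)** For finitely supported $a,b\in\mathbb Z^{\mathbb Z^d}$, the variables $\cos(a\cdot\theta)$ and $\cos(b\cdot\theta)$ have nonnegative means and nonnegative covariance. Their means therefore increase with all couplings and fields [Ginibre (1970)].

**(F2)** For $h>0$, $\psi$ is analytic in $h$ [Dunlop and Newman (1975)], and the translation-invariant Gibbs state is unique [Messager, Miracle-Solé and Pfister (1978)]. Hence $\psi$ is $C^1$ there, with gradient $(e,m)$, and $m$ is strictly increasing in $h$.

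**(F3)** The infrared bound of Fröhlich, Simon and Spencer (1976) gives $\sum_x\langle\sin\theta_0\sin\theta_x\rangle_{\beta,h}^2\le C$ for $\beta\ge\beta_c$ and $h>0$. Together with the monotonicity of Messager and Miracle-Solé (1977), it gives $\langle S_0\cdot S_x\rangle_{\beta_c,0}\le CK(x)$; see Fröhlich (1982).

### 4.1. The Stein identity and its iteration

An *environment* is a map $r:\mathbb Z^d\to[0,1]$. Put $\varphi_x=r_xS_x=(\varphi^1_x,\varphi^2_x)$, and let $\langle\cdot\rangle_r$ be the model with weight
$$
\exp\Big(\beta\sum_{xy}\varphi_x\cdot\varphi_y+h\sum_x\varphi_x^1\Big).
$$
If $r$ has finite support, $Z_r$ is the integral of this weight against $\prod d\theta_x/2\pi$. In general, $\langle\cdot\rangle_r$ is the limit along $r1_{\Lambda_R}$.

We omit $r$ when $r\equiv1$, and show $(\beta,h)$ as a superscript when needed. The superscripts $0$, $c$ and $*$ stand for $(\beta,0)$, $(\beta_c,0)$ and $(\min(\beta,\beta_c),0)$. We write $m=m(\beta,h)$.

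If $\varphi$ is uniform on a circle of radius $a$, the divergence theorem gives the Stein identity
$$
E\,\varphi^\alpha F(\varphi)=\int_0^1a^2\rho\,E(\partial_\alpha F)(\rho\varphi)\,d\rho,\qquad\alpha=1,2. \tag{4.1}
$$
Apply it at one site to a polynomial $F$ times the Gibbs weight. The derivative of the weight produces the neighbouring spins, to which (4.1) can be applied again.

The iteration is recorded by a *path* $\omega=(x_0,\rho_0,\dots,x_k,\rho_k)$, with $x_i\sim x_{i+1}$ and $0<\rho_i<1$. We also write $\omega$ for the environment $\omega_z=\prod_{i:x_i=z}\rho_i$, and $\omega^i$ for the one produced by the visits before the $i$th. On paths starting at $x$, define
$$
w_r^x(d\omega)=\beta^k\frac{Z_{r\omega}}{Z_r}\prod_{i=0}^k(r_{x_i}\omega^i_{x_i})^2\rho_i\,d\rho_i .
$$
Let $\xi_i$ be half the decrease of the squared radius at the $i$th visit, and let $\sigma_z=\sum_{i:x_i=z}\xi_i$. Then $(r\omega)^2=r^2-2\sigma$, and
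$$
w_r^x(d\omega)=\beta^k(Z_{r\omega}/Z_r)\prod_id\xi_i\qquad\text{on }\{2\sigma\le r^2\}. \tag{4.2}
$$
In finite volume $\sum_i\xi_i$ is bounded, so the remainder after $k$ iterations decays factorially in $k$. Therefore
$$
\langle\varphi_x^\alpha F\rangle_r=\int w_r^x(d\omega)\Big\langle\frac{\partial F}{\partial\varphi^\alpha_{x_k}}+h1_{\{\alpha=1\}}F\Big\rangle_{r\omega}. \tag{4.3}
$$
In particular,
$$
\begin{aligned}
T_r(x,y)&:=\langle\varphi_x^2\varphi_y^2\rangle_r=w_r^x(x_k=y),\\
M_r(x)&:=\langle\varphi^1_x\rangle_r=h\sum_yT_r(x,y),\\
\Psi_r(x,y)&:=\langle\varphi_x\cdot\varphi_y\rangle_r-2T_r(x,y)=h\int w_r^x(d\omega)M_{r\omega}(y).
\end{aligned} \tag{4.4}
$$
By (F1), $M_r(x)\le r_xm$, and hence $0\le\Psi_r(x,y)\le r_xm^2$. Also $m\ge ch$ for $h\le1$.

The measure (4.2) is invariant under reversal of the path. Splitting a time $\xi_i$ into two parts and reversing the first part of the path gives
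$$
\sum_x\int w_r^x(d\omega)\,\sigma_zF(r\omega)=\int w_r^z(d\omega_1)\int w^z_{r\omega_1}(d\omega_2)F(r\omega_1\omega_2). \tag{4.5}
$$

Interpolation of the radii from $r$ to $r\omega$ writes $-\log(Z_{r\omega}/Z_r)$ as an integral of terms $\beta\langle\varphi_x\cdot\varphi_y\rangle$ and $h\langle\varphi^1_x\rangle$, with nonnegative coefficients. By (F1), $Z_{r\omega}/Z_r$ is thus at most one and decreases in $\beta$, $h$ and $r$. For $\beta'\le\beta$, $h'\le h$ and any environment $s$, we obtain
$$
(\beta'/\beta)^kw_r^{\beta,h}\le w_r^{\beta',h'},\qquad w_{rs}\ge w_r\prod_is_{x_i}^2 . \tag{4.6}
$$

Write each factor $\beta$ as $\beta'+(\beta-\beta')$, and call a step *marked* if it takes the second term. Cutting the path at its last marked step and using (4.6) gives
$$
T_r(x,y)\le T_r^{\beta',0}(x,y)+(\beta-\beta')\sum_{z\sim z'}T_r(x,z)T^{\beta',0}(z',y). \tag{4.7}
$$
The same argument applies to couplings that depend on the edge. If we keep the field and sum over $y$, it gives
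$$
0\le h/m(\beta',h)-h/m(\beta,h)\le2d(\beta-\beta'). \tag{4.8}
$$
At $h=0$ it shows that $\chi$ is continuous below $\beta_c$ and that $\chi(\beta)\ge1/(2d(\beta_c-\beta))$.

Let $N_z$ be the number of visits to $z$, and put $\Gamma_r(x,z)=1_{\{x=z\}}+\beta\sum_{z'\sim z}T_r(x,z')$. Cutting the path at a visit gives
$$
h\int N_z\,dw_r^x\le m\Gamma_r(x,z),\qquad\int_{x_k=y}N_z\,dw_r^{x,*}\le CK(x-z)K(z-y). \tag{4.9}
$$
Since $\sum_z\Gamma_r(x,z)\le Cm/h$, these bounds control the length of the path uniformly in the volume. The formulas above therefore pass to infinite volume if $h>0$, or if $h=0$ and $\beta\le\beta_c$. Zero-field quantities with $\beta>\beta_c$ are used only in finite volume.

### 4.2. Properties of the walk

Assume that $\beta$ is close to $\beta_c$ and $0<h\le1$. Put
$$
\varepsilon=t_+^{d/4}m/h,\qquad\gamma=t_+^{d/2}m/h,\qquad\bar K=K+\gamma,
$$
and assume that $\varepsilon\le1$. Both $\varepsilon$ and $\gamma$ vanish when $\beta\le\beta_c$.

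**Lemma 4.1.** *The following hold for all environments $r$ and $s$.*

(i) *We have $(T_r+\Gamma_r)(x,z)\le C\bar K(x-z)$. For every $X\subset\mathbb Z^d$,*
$$
\sum_{z\in X}(T_r+\Gamma_r)(x,z)\bar K(z-y)\le C\sum_{z\in X}K(x-z)K(z-y)+C\varepsilon .
$$

(ii) *We have*
$$
0\le M_r(x)-M_{rs}(x)\le m\sum_z(1-s_z^2)\Gamma_r(x,z),
$$
$$
0\le T^*_r(x,y)-T^*_{rs}(x,y)\le C\sum_{z:s_z<1}K(x-z)K(z-y).
$$

(iii) *Regard $\varphi_x$ as a complex number, and let $F$ be a product of $p$ factors $\varphi_x$ and $q$ factors $\bar\varphi_y$. Then*
$$
0\le\langle F\rangle_r-\langle F\rangle_r^*\le\begin{cases}C_F(t_++m^2),&p=q,\\ C_Fm,&p\ne q,\end{cases}
\qquad 0\le\langle F\rangle_r^*-\langle F\rangle^*_{r1_{\Lambda_R}}\le C_FR^{4-d}.
$$

**Proof.** (i) If $t\le0$, then $T_r\le T^c\le C_1K$ by (4.6), (F1) and (F3). Let $t>0$. Fix $r$ and $x$, and put
$$
\vartheta=\sup_y\big(T_r(x,y)-2C_1K(x-y)\big)_+ .
$$
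Apply (4.7) with $\beta'=\beta_c$, and split the sum at $|z-y|=\ell:=c_0t^{-1/2}$.

The distant terms contribute at most $Ct\ell^{2-d}m/h$, which is a constant multiple of $\gamma$. For the near terms we use
$$
\sum_{|z-y|\le\ell}K(x-z)K(z-y)\le C\ell^2K(x-y).
$$
They contribute at most $Cc_0^2(2C_1K(x-y)+\vartheta)$. Choosing $Cc_0^2\le1/2$ gives $\vartheta\le C\gamma$.

For the sum in (i), write $(T_r+\Gamma_r)(x,\cdot)=f_1+f_2$ with $0\le f_1\le CK(x-\cdot)$ and $0\le f_2\le C\gamma$. The $\ell^1$ norm of $f_1+f_2$ is at most $Cm/h$, and $\gamma m/h=\varepsilon^2$. Hence $\|f_2\|_2\le C\varepsilon$, and the Cauchy–Schwarz inequality gives the bound.

(ii) The lower bounds are (F1). The upper bounds follow from (4.6) and (4.9), because $1-\prod_is_{x_i}^2\le\sum_zN_z(1-s_z^2)$.

(iii) The lower bounds are again (F1). In complex form, (4.3) joins a factor $\varphi_x$ either to a factor $\bar\varphi_y$, with weight $2w$, or to the field, with weight $hw$. In every environment, the total weight of the first operation is at most $2$, and that of the second is at most $m$. Apply this rule and its conjugate until no factor remains.

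If $p\ne q$, every term uses the field. If $p=q$, a term that uses the field does so at least twice. It remains to consider complete pairings.

Let steps be marked as in (4.7), with $\beta'=\min(\beta,\beta_c)$. By (4.6), the pairings with no marked step sum to at most $\langle F\rangle^*_r$. Those with a marked step contribute at most $C_Ft_+$, by the cut used in (4.7) and part (i). For the last bound, use (4.6) on pairings that stay in $\Lambda_R$ and (4.9) on the others. ∎

The next lemma represents the field by a dilute gas of paths. It takes the place of the ghost cluster in the random current representation of the Ising model.

**Lemma 4.2.** *Let $r$ have finite support. There is a random finite family of paths $\omega_i$ such that, with $\hat r^2=r^2-2\sum_i\sigma(\omega_i)$,*
$$
T_r(x,y)=E\,T^0_{\hat r}(x,y),\qquad E\sum_if(\omega_i)=\frac{h^2}2\sum_x\int f\,dw_r^x . \tag{4.10}
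$$
*The number $N$ of paths visiting a finite set $X$ satisfies*
$$
EN\le C|X|m^2,\qquad EN(N-1)\le C|X|^2m^4 .
$$
*Moreover, in infinite volume,*
$$
\langle S_0\cdot S_x\rangle\ge2T^*(0,x)+m^2\big(1-C\,K*K(x)-C\varepsilon\big). \tag{4.11}
$$

**Proof.** Let $F$ be a polynomial in the second components. Expand $\exp(h\sum\varphi_x^1)$ and apply (4.3) at zero field. Odd powers vanish, and the power $2j$ gives $(2j-1)!!$ pairings. Thus
$$
Z_r\langle F\rangle_r=\sum_{j\ge0}\frac{(h^2/2)^j}{j!}\int\nu(d\omega_1)\cdots\nu(d\omega_j)\,Z^0_{\hat r}\langle F\rangle^0_{\hat r}.
$$
Here $\nu(d\omega)=\beta^k\prod d\xi_i$ is summed over all sequences of neighbouring sites, and the integral is restricted to $\hat r^2\ge0$. The case $F=1$ defines the law of the family, and $F=\varphi_x^2\varphi_y^2$ gives the first identity.

Fix one path and sum over the others. This restores the field and gives the second identity. Fixing two paths gives the analogous formula for pairs. By (4.9) and the symmetry of $T_r$,
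$$
h^2\sum_x\int N_z\,dw^x_r\le Cm^2
$$
in every environment. This proves the bounds on $N$.

By (F1) and Lemma 4.1(ii),
$$
T(0,x)\ge ET^*_{\hat r}(0,x)\ge T^*(0,x)-Cm^2K*K(x).
$$
By (4.4), (4.9) and Lemma 4.1(ii),
$$
\Psi(0,x)\ge m^2\Big(1-\sum_z\Gamma(0,z)\Gamma(x,z)\Big).
$$
Lemma 4.1(i) now gives (4.11). ∎

For $\beta\le\beta_c$, define
$$
D_r(x,y)=\langle\varphi_x\cdot\varphi_y\rangle_r-\langle\varphi_x\cdot\varphi_y\rangle^0_r=\Psi_r(x,y)-2(T_r^0-T_r)(x,y).
$$
By (F1) and (4.6),
$$
0\le D_r(x,y)\le\Psi_r(x,y)\le r_xm^2. \tag{4.12}
$$
We need a lower bound for neighbouring sites. As in Aizenman (1982), we transfer it from a distant pair. The duplication argument comes from Messager, Miracle-Solé and Pfister (1978).

**Lemma 4.3.** (i) *Let $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ have $r\equiv1$, the same $\beta$, and fields $h\ge h'\ge0$. Suppose that*
$$
\langle\cos a\cdot\theta\rangle-\langle\cos a\cdot\theta\rangle'\le C_a\delta\qquad\text{whenever }\textstyle\sum_xa_x=0 .
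$$
*Then $\nu(x)=\langle S_0\cdot S_x\rangle-\langle S_0\cdot S_x\rangle'$ satisfies $\nu(x)\le C_x(\delta\nu(\mathbf e))^{1/2}$.*

(ii) *For $\beta<\beta_c$ close to $\beta_c$, we have $D(0,\mathbf e)\ge cm^2$ and $\chi(\beta)\le C/(\beta_c-\beta)$.*

**Proof.** (i) Work in a finite box, with independent samples $\theta,\theta'$ from the two models. Write $c_a=\cos a\cdot\theta$ and $c'_a=\cos a\cdot\theta'$. Substitute $\theta=\zeta-\zeta'$ and $\theta'=\zeta+\zeta'$. Then
$$
c_a+c_a'=2\cos(a\cdot\zeta)\cos(a\cdot\zeta'),\qquad c_a-c'_a=2\sin(a\cdot\zeta)\sin(a\cdot\zeta').
$$
Expanding the joint weight shows that $E(c_a-c_a')f(\zeta)f(\zeta')$ is a sum of squares, for any real $f$.

Take $f(\zeta)=1+y\cos(2b\cdot\zeta)$, so that
$$
f(\zeta)f(\zeta')=1+2yc_bc_b'+y^2(c_{2b}+c'_{2b})/2 .
$$
The resulting quadratic in $y$ is nonnegative. Its discriminant gives, also in infinite volume,
$$
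\big(\langle c_ac_b\rangle\langle c_b\rangle'-\langle c_b\rangle\langle c_ac_b\rangle'\big)^2\le\tfrac12\big(\langle c_a\rangle-\langle c_a\rangle'\big)\,E(c_a-c'_a)(c_{2b}+c'_{2b}).
$$
Choose $b\cdot\theta=\theta_0-\theta_x$ and $a\cdot\theta=\theta_x-\theta_{x+\mathbf e}$. The last expectation is at most $C_x\delta$, by the hypothesis. By (F1), $\langle c_b\rangle'\ge c_x>0$ and $\langle c_ac_b\rangle-\langle c_ac_b\rangle'\ge\nu(x+\mathbf e)/2$. Therefore
$$
\nu(x+\mathbf e)\le C_x\big(\nu(x)+(\delta\nu(\mathbf e))^{1/2}\big).
$$
Induction on $|x|_1$ proves (i).

(ii) By Lemma 4.1(iii), part (i) applies with $h'=0$ and $\delta=m^2$. By (4.11), $\nu(x)\ge m^2/2$ for some fixed $x$. Hence $D(0,\mathbf e)\ge cm^2$.

For $\beta_1<\beta_2<\beta_c$, computing a double increment of $\psi$ in two ways gives
$$
\int_0^h\big(m(\beta_2,s)-m(\beta_1,s)\big)ds=d\int_{\beta_1}^{\beta_2}D^{\beta,h}(0,\mathbf e)\,d\beta. \tag{4.13}
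$$
Below $\beta_c$ we have $m/h\uparrow\chi$ as $h\downarrow0$, by (4.4), (4.6) and Lemma 4.1(iii). Dividing (4.13) by $h^2$ gives $\chi(\beta_2)-\chi(\beta_1)\ge c\int\chi^2d\beta$. Thus $1/\chi$ decreases at rate at least $c$, and the bound on $\chi$ follows. ∎

### 4.3. The walk at the critical point

Call a sequence $(\beta_n,h_n)\to(\beta_c,0)$ *admissible* if $h_n>0$, $m\to0$ and $\varepsilon\to0$. We usually suppress $n$.

Along such a sequence, Lemma 4.1(iii) shows that if $r_n\to r$ pointwise, then
$$
\langle F\rangle_{r_n}\to\langle F\rangle_r^c\quad\text{and}\quad\langle F\rangle^*_{r_n}\to\langle F\rangle_r^c \tag{4.14}
$$
for every continuous local function $F$ of $\varphi$. This includes the ratios $Z_{r\omega}/Z_r$. Since $\sum_xT^c(0,x)=\infty$, it also gives $h/m\to0$.

The following Liouville theorem is the central step. It says that the local effect of a small magnetization does not depend on how that magnetization was produced. The argument has the form of a zero–two law; compare Derriennic (1976).

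**Lemma 4.4.** *Let $r>0$ everywhere and $r=1$ off a finite set. Along every admissible sequence, $M_r(x)/m$ converges to a limit $\lambda(r,x)$ that does not depend on the sequence.*

**Proof.** Call such a pair $(r,x)$ a state, and let $o=(1,0)$. By Lemma 4.1(ii) and the Arzelà–Ascoli theorem, we may pass to a subsequence along which $M_r(x)/m$ converges for every state. Any limit $\lambda$ is invariant under joint translation of $r$ and $x$. It satisfies $0\le\lambda\le1$, $\lambda(o)=1$ and
$$
|\lambda(r,x)-\lambda(rs,x)|\le C\sum_{z:s_z<1}K(x-z). \tag{4.15}
$$
One application of (4.1), together with (4.14) and $h/m\to0$, gives $\lambda=Q\lambda$. Here
$$
Qf(r,x)=\beta_c\sum_{y\sim x}\int_0^1r_x^2\rho\,\frac{Z^c_{r'}}{Z^c_r}f(r',y)\,d\rho,
$$
and $r'$ is $r$ with $r_x$ replaced by $\rho r_x$.

Let $U_p=\sum_{k\ge0}p(1-p)^kQ^k$, regarded as a measure on trajectories, and let $\beta'=(1-p)\beta_c$. By (4.6), the trajectories from $(r,x)$ that end at $y$ have $U_p$-mass at most $p\Gamma^{\beta',0}(x,y)$. For each fixed site $z$, therefore,
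$$
U_p[K(\,\cdot-z)](r,x)\le Cp. \tag{4.16}
$$

Define $\Theta(r,x)=\sum_zK(x-z)\log(1/r_z)$. Along a trajectory from $o$, $\log(1/r_z)$ is the sum of $\log(1/\rho_i)$ over the visits to $z$. Cut the trajectory at such a visit, and use $\int_0^1\rho\log(1/\rho)\,d\rho<\infty$ and Lemma 4.3(ii). We get
$$
U_p\Theta(o)\le Cp\sum_z\Gamma^{\beta',0}(0,z)\sum_yK(y-z)^2\le C,\qquad U_p1(o)\ge U_p\lambda(o)=1. \tag{4.17}
$$

Now let $\lambda,\lambda'$ be two limits, possibly from different sequences, and put $f=\lambda'-\lambda$. Let $f_\pm$ be the positive and negative parts of $f$. Since $Qf_\pm\ge f_\pm$, the functions $Q^kf_\pm$ increase to $Q$-harmonic functions $f^+\le\lambda'$ and $f^-\le\lambda$, with $f^+-f^-=f$.

Put $\alpha=f^+(o)=f^-(o)$. Since $\min(f^+,f^-)=f^+-f_+$, we have
$$
U_p[\min(f^+,f^-)](o)=\alpha-U_pf_+(o)\to0\qquad\text{as }p\to0. \tag{4.18}
$$

Suppose that $\alpha>0$, and fix a state $(r,x)$. For a trajectory $\omega$ from $(1,x)$, let $y$ be its endpoint, and let $I$ be the product of $r_{x_i}^2$ over its completed visits. By (4.6), (4.15) and (4.16),
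$$
f^+(r,x)\ge U_pf_+(r,x)\ge\int I\,d\pi_p-C_rp,\qquad\pi_p(d\omega)=f_+(\omega,y)\,U_p((1,x),d\omega).
$$
The mass of $\pi_p$ tends to $\alpha$. Because $f_+\le\lambda'\le1$ and $\lambda'$ is harmonic,
$$
\int N_z\,d\pi_p\le\Gamma^c(x,z)\le CK(x-z).
$$
Hence $\int\log(1/I)\,d\pi_p\le C\Theta(r,x)$. Jensen's inequality gives $f^+\ge\alpha e^{-C\Theta/\alpha}$, and the same bound holds for $f^-$. A second use of Jensen's inequality, with (4.17), bounds the left side of (4.18) below by $\alpha e^{-C/\alpha}$. This is a contradiction.

Thus $\alpha=0$, and $f(\omega,y)=0$ for almost every trajectory from any $(1,x)$. The measure $U_p((r,x),\cdot)$ is absolutely continuous with respect to $U_p((1,x),\cdot)$. So (4.15) and (4.16) give $|f(r,x)|\le U_p|f|(r,x)\le C_rp$ for every state. Letting $p\to0$ proves $f=0$. ∎

We also need environments that contain long paths. Along an admissible sequence, say that $r_n\to r$ *regularly* if $r_n\to r$ pointwise, $r>0$ everywhere, and
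$$
\lim_{R\to\infty}\limsup_n\sum_{|z|>R,\ r_n(z)<1}\bar K(z)=0 .
$$
A uniformly bounded sequence of measurable functions $F_n$ is *stable*, with measurable limit $F$, if $F_n(r_n)\to F(r)$ whenever $r_n\to r$ regularly along a subsequence.

By Lemmas 4.4 and 4.1(ii), $M_r(x)/m$ is stable. Its limit, still written $\lambda(r,x)$, is obtained by setting $r=1$ outside $\Lambda_R$ and letting $R\to\infty$. Define
$$
\mathcal W_xF_n(r)=\frac hm\int w_r^x(d\omega)F_n(r\omega).
$$

**Lemma 4.5.** *If $F_n$ is stable with limit $F$, then $\mathcal W_xF_n$ is stable with limit $\int F\,d\pi_{r,x}$. The measure $\pi_{r,x}$ depends only on $(r,x)$. It is carried by environments $s>0$ with $\sum_{s_z<1}K(z)<\infty$.*

**Proof.** Let $r_n\to r$ regularly, and put $\pi_n=(h/m)w^x_{r_n}$. The mass of $\pi_n$ tends to $\lambda(r,x)$. If this is zero, take $\pi_{r,x}=0$.

Paths that stop within $k$ steps have mass $O_k(h/m)$. On the other paths, the density of the first $k$ steps is bounded. It converges to the density of $Q^k((r,x),d\omega)\lambda(r\omega,x_k)$.

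Cutting a path at two visits and using Lemma 4.1(i), we have
$$
\int\sum_ii\,1_{\{x_i=z\}}\,d\pi_n\le C\sum_y\Gamma_{r_n}(x,y)\bar K(y-z)\le C .
$$
So the paths that visit $z$ after step $k$ have mass at most $C/k$. It follows that the law of $r_n\omega$ under $\pi_n$ converges weakly, in the product topology. The limit $\pi_{r,x}$ depends only on $(r,x)$ and is carried by positive environments.

Let $X_{n,R}$ be the sum of $\bar K(z)$ over the visited sites with $|z|>R$. By (4.9) and Lemma 4.1(i), $\int X_{n,R}\,d\pi_n\le C_xR^{4-d}+C\varepsilon$. Normalize $\pi_n$, pass to a subsequence, and use Skorokhod's theorem to make $r_n\omega$ and all the $X_{n,R}$ converge almost surely.

The limits $X_R$ decrease in $R$, and their means tend to zero. Hence $X_R\to0$ almost surely, and $r_n\omega$ converges regularly. Bounded convergence completes the proof. ∎

### 4.4. The energy and the cubic term

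**Lemma 4.6.** (i) *Let $u\sim v$. Along admissible sequences with $\beta\le\beta_c$, $D_r(u,v)/m^2$ is stable. Its limit $\kappa(r;u,v)$ does not depend on the sequence.*

(ii) *Put $A=2d\kappa(1;0,\mathbf e)$. Then $A>0$, and there is a constant $C_0$ such that, along every admissible sequence,*
$$
e(\beta,h)=e_c+C_0t+\tfrac12Am^2+o(|t|+m^2). \tag{4.19}
$$
*Also $e(\beta,0)=e_c+C_0t+o(t)$ as $t\uparrow0$.*

**Proof.** Recall that $\langle\varphi_u\cdot\varphi_v\rangle_r=2T_r(u,v)+\Psi_r(u,v)$. By (4.4) and Lemma 4.5, $\Psi_r(u,v)/m^2$ is stable, with a limit independent of the sequence.

It remains to expand $T_r=T_r(u,v)$. We use Lemma 4.2 in finite volume. The errors below are uniform in the volume, which is sent to infinity before $n$.

Fix a large $\ell$. For an environment $s$, let $s'$ equal $s$ on $\Lambda_\ell$ and $r$ elsewhere. Put
$$
\Phi(s)=T_r^*-T^*_{s'},\qquad V(s)=\tfrac12\sum_{z\in\Lambda_\ell}|r_z^2-s_z^2| .
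$$
By Lemmas 4.1(ii) and 4.2,
$$
T^*_r-ET^*_{\hat r}=E\Phi(\hat r)+O(m^2\ell^{4-d}).
$$
Unless two paths visit $\Lambda_\ell$, $\Phi(\hat r)$ is the sum of the values of $\Phi$ for the individual paths. Hence (4.10) gives
$$
E\Phi(\hat r)=\frac{h^2}2\sum_x\int w_r^x(d\omega)\Phi(r\omega)+O_\ell(m^4).
$$

The function $T^*$ is Lipschitz in each radius, so $|\Phi|\le C_\ell V^{1/2}$. Also $V(r\omega)=\sum_{z\in\Lambda_\ell}\sigma_z$. Replace $\Phi$ by $V\Phi/\max(V,\delta)$ and apply (4.5). We obtain
$$
\frac{T_r^*-ET^*_{\hat r}}{m^2}=\frac12\sum_{z\in\Lambda_\ell}\mathcal W_z\mathcal W_z\Big[\frac{\Phi}{\max(V,\delta)}\Big](r)+O(\ell^{4-d})+O_\ell(\delta^{1/2}+m^2). \tag{4.20}
$$
When $r=r_n$ converges regularly, the function in brackets is stable by (4.14). By Lemma 4.5, the main term converges to a number depending only on $\ell$, $\delta$ and $\lim r_n$. Let $\delta\to0$ and then $\ell\to\infty$. The left side of (4.20) therefore has a limit that depends only on $\lim r_n$.

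If $\beta\le\beta_c$, then $ET^*_{\hat r}=T_r$, and (i) follows. Lemma 4.3(ii) gives $A>0$.

For (ii), take $r\equiv1$, and suppose first that $t>0$. Then
$$
T=ET^c_{\hat r}+E(T^0_{\hat r}-T^c_{\hat r}),
$$
and the first term is described by (4.20). In the second term, raise the couplings from $\beta_c$ to $\beta$ in two stages: first on the edges not contained in $\Lambda_\ell$, and then on the rest.

By (4.7), (F1), (4.10) and Lemma 4.1(i), the first stage contributes at most
$$
Ct\sum_{|z|\ge\ell}T(u,z)K(z-v)\le Ct(\ell^{4-d}+\varepsilon).
$$
The second stage contributes $t$ times an average of
$$
\sum_{xy\subset\Lambda_\ell}\operatorname{Cov}(\varphi_u^2\varphi_v^2,\ \varphi_x\cdot\varphi_y) \tag{4.21}
$$
over the interpolating zero-field states.

For each $R$, we have $\hat r=1$ on $\Lambda_R$ with probability tending to one. On this event, (F1) places the expectation of every complex monomial in these states between its values under $\langle\cdot\rangle^c_{1_{\Lambda_R}}$ and $\langle\cdot\rangle_{\beta,h}$. By Lemma 4.1(iii), the average of (4.21) tends to its value in the critical state.

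The critical covariances are nonnegative by (F1), and summable by (4.7) and (F3). If $C'$ is their sum over all edges, we conclude that
$$
E(T^0_{\hat r}-T^c_{\hat r})=C't+o(t).
$$
For $t<0$, the same two stages, without the gas, give $T^0-T^c=C't+o(t)$. This proves (ii) with $C_0=2dC'$. ∎

**Lemma 4.7.** *There is $B\in(0,\infty)$ such that, if $\beta\to\beta_c$ from below and $\chi(\beta)m^2\to0$, then*
$$
\frac hm=\frac1{\chi(\beta)}+(B+o(1))m^2 .
$$

**Proof.** Such sequences are admissible. In this proof write $w$ for the path measure from the origin, with $r\equiv1$ and field $h$. Write $\tilde w$ for the same measure at zero field. Their masses are $m/h$ and $\chi=\chi(\beta)$. By (4.6), $\tilde w=e^\Delta w$ with $\Delta\ge0$.

For an environment $s$ and $0\le q<1$, put $s^{(q)}=(1-q+qs^2)^{1/2}$. Differentiating both partition functions along $\omega^{(q)}$ gives
$$
\Delta(\omega)=\sum_z\sigma_z\int_0^1H_z(\omega^{(q)})\,dq,\qquad H_z(s)=s_z^{-2}\Big(\beta\sum_{y\sim z}D_s(z,y)+hM_s(z)\Big).
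$$
By (4.12), $0\le H_z(s^{(q)})\le Cm^2(1-q)^{-1/2}$. Thus $\Delta\le Cm^2\sum_z\sigma_z$.

Splitting the path once or twice, as in (4.5), gives
$$
\int\sum_z\sigma_z\,d\tilde w\le\chi^2,\qquad\int\Big(\sum_z\sigma_z\Big)^2d\tilde w\le2\chi^3 .
$$
Since $\chi-m/h=\int(e^\Delta-1)\,dw$, it follows that
$$
\frac m{h\chi}\to1,\qquad\chi-\frac mh=\int\Delta\,dw+O(m^4\chi^3). \tag{4.22}
$$
Translation invariance and (4.5) give
$$
h^2\int\Delta\,dw=m^2\int_0^1\mathcal W_0\mathcal W_0\big[s\mapsto H_0(s^{(q)})\big](1)\,dq .
$$
The map $s\mapsto s^{(q)}$ preserves regular convergence. By Lemmas 4.5 and 4.6 and dominated convergence, the right side is $(B+o(1))m^4$, where
$$
B=\beta_c\int_0^1dq\int\Pi(ds)\,(s_0^{(q)})^{-2}\sum_{y\sim0}\kappa(s^{(q)};0,y),\qquad\Pi=\int\pi_{1,0}(dr)\,\pi_{r,0}.
$$
Together with (4.22), this is the stated expansion.

It remains to show that $B>0$. The mass of $\Pi$ is $\lim\Psi(0,0)/m^2$. By (F1), translation invariance, (4.12) and Lemma 4.3(ii),
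$$
\Psi(0,0)=\langle\cos2\theta_0\rangle\ge\langle\cos(\theta_0+\theta_{\mathbf e})\rangle\langle\cos(\theta_0-\theta_{\mathbf e})\rangle\ge c\Psi(0,\mathbf e)\ge cm^2 .
$$
So $\Pi\ne0$.

For $\Pi$-almost every $s$ we have $\sum_{s_z<1}K(z)<\infty$. Hence $s^{(q)}\to1$ regularly as $q\to0$, and each constant sequence $s^{(q)}$ converges regularly to itself. Stability and a diagonal argument give $\kappa(s^{(q)};0,y)\to A/(2d)>0$. Since $\kappa\ge0$, we conclude that $B>0$. ∎

## 5. Proof of main results

Lemma 4.6 is an approximate Hamilton–Jacobi equation for the pressure, and Lemma 4.7 supplies its initial data. Following characteristics of this kind goes back to the extrapolation principles of Aizenman and Fernández (1986).

### 5.1. Proof of Theorem 1.1 for $t\le0$

Insert Lemma 4.6(i) in (4.13), divide by $h^2$, and let $h\to0$. This shows that $1/\chi$ decreases at rate $A+o(1)$ near $\beta_c$. Since $\chi\to\infty$,
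$$
1/\chi(\beta)\sim A(\beta_c-\beta). \tag{5.1}
$$

For $\beta<\beta_c$, let $h(\beta,v)$ be the field at which the magnetization equals $v$. Put
$$
J(\beta,v)=\int_0^vh(\beta,s)\,ds=\max_{h\ge0}\{hv-\psi(\beta,h)+\psi(\beta,0)\}.
$$
The envelope theorem and Lemma 4.6(i) give, as $(\beta,v)\to(\beta_c,0)$,
$$
\partial_\beta J=e(\beta,0)-e(\beta,h(\beta,v))=-\big(\tfrac12A+o(1)\big)v^2. \tag{5.2}
$$

Fix $\delta>0$. By Lemma 4.7 and (5.1), there is $N$ such that, for $\beta$ close to $\beta_c$ and $|t|\ge Nv^2$,
$$
\Big|J(\beta,v)-\frac{v^2}{2\chi(\beta)}-\frac{Bv^4}4\Big|\le\delta v^4 .
$$
If $|t|<Nv^2$, apply this at $\beta'=\beta_c-Nv^2$ and integrate (5.2) from $\beta'$ to $\beta$. The additional error is $o(Nv^4)$. As $\delta$ is arbitrary, in both cases
$$
J(\beta,v)=(1+o(1))G_t(v)\qquad\text{as }(t,v)\to(0,0),\ t<0 .
$$

Since $J$ is convex in $v$, comparison with its difference quotients at $(1\pm\delta)v$ gives
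$$
h(\beta,v)=(1+o(1))g_t(v).
$$
In particular, for every small fixed $v$, $h(\beta,v)$ stays bounded away from zero as $\beta\uparrow\beta_c$. Hence $m\to0$ as $h\to0$, uniformly in $\beta<\beta_c$, and the last display gives $m/m_0\to1$. The case $t=0$ follows from (4.8). ∎

### 5.2. Proof of Theorem 1.2

By Section 5.1 and (4.8), $h/m\ge ch^{2/3}-2dt_+$. This bounds $m$ when $h\ge Ct_+^{3/2}$. Monotonicity in $h$ then gives
$$
m\le C(h^{1/3}+t_+^{1/2}) \tag{5.3}
$$
throughout a neighbourhood of the critical point.

For large $L$, define
$$
F_L(\tau,\eta)=L^4\big[\psi(\beta_c+\tau L^{-2},\eta L^{-3})-\psi(\beta_c,0)-e_c\tau L^{-2}\big]-\tfrac12C_0\tau^2,
$$
$$
F(\tau,\eta)=\max_v\{\eta v-G_\tau(v)\}.
$$
For $\tau\le0$ and $\eta\ge0$, we have $F_L\to F$ by Section 5.1 and the last assertion of Lemma 4.6.

Let $\tau>0$ and $\eta>0$, and put $u=\partial_\eta F_L=Lm$. By (5.3), $u\le C(\eta^{1/3}+\tau^{1/2})$ for large $L$. On compact sets with $\eta$ bounded away from zero, this gives $\varepsilon=O(L^{2-d/2})$. Thus (4.19) applies, and uniformly on such sets,
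$$
\partial_\tau F_L=\tfrac12Au^2+o(1). \tag{5.4}
$$

For the lower bound, fix $v\ge0$. By (5.4),
$$
\frac d{ds}F_L(\tau-s,\eta+Asv)=-\tfrac12Au^2+Auv+o(1)\le\tfrac12Av^2+o(1).
$$
Integrating over $0\le s\le\tau$, we get
$$
F_L(\tau,\eta)\ge F(0,\eta+A\tau v)-\tfrac12A\tau v^2-o(1)\ge\eta v-G_\tau(v)-o(1).
$$

For the upper bound, solve $\eta'(s)=Au(\tau-s,\eta(s))$ with $\eta(0)=\eta$. The bound on $u$ keeps the solution in a fixed compact set. Let $\bar v$ be the average of $u$ along it. By (5.4) and Jensen's inequality,
$$
F_L(\tau,\eta)\le F(0,\eta+A\tau\bar v)-\tfrac12A\tau\bar v^2+o(1).
$$
The right side is at most $F(\tau,\eta)+o(1)$, because $\bar vv-\bar v^2/2\le v^2/2$ for all $v$.

So $F_L\to F$ for $\eta>0$. The bound on $u$ extends this to $\eta=0$, and evenness extends it to all real $\eta$. The functions $F_L+C_0\tau^2/2$ are convex, so the convergence is locally uniform. Taking $L=(|t|^{1/2}+h^{1/3})^{-1}$ proves the theorem. ∎

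### 5.3. Proof of Theorem 1.1 for $t>0$

By convexity, $Lm=\partial_\eta F_L\to\partial_\eta F=m_0(\tau,\eta)$, locally uniformly on $\eta>0$. This proves the theorem when $h/t^{3/2}$ is bounded away from zero. By monotonicity in $h$ and continuity of $m_0$, it only remains to show that
$$
\liminf_{t\downarrow0}m^*(\beta_c+t)^2/t\ge A/B. \tag{5.5}
$$

Take $h=t^{3/2}/\log(1/t)$. By (5.3), this choice is admissible. Choose $0<h'<h$ so that $m'=m(\beta,h')$ satisfies $m'^2\le m^*(\beta)^2+t^2$. Primes will refer to the field $h'$.

Put $L=t^{-1/2}$. Both $L^3h$ and $L^3h'$ tend to zero, and $F(\tau,0)=A^2\tau_+^2/(4B)$ is differentiable. Convexity in $\tau$ therefore shows that $e(\beta,h)$ and $e(\beta,h')$ both equal
$$
e_c+C_0t+\frac{A^2}{2B}t+o(t). \tag{5.6}
$$
Comparison with (4.19) gives $m^2\sim At/B$.

By (F1) and Lemma 4.1(iii), Lemma 4.3(i) applies to these two states with $\delta=t$. By (5.6), $\nu(\mathbf e)=o(t)$. Hence, for each fixed $x$,
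$$
\langle S_0\cdot S_x\rangle-\langle S_0\cdot S_x\rangle'=o(t).
$$
The first term is bounded below by (4.11). By (4.4) and (4.7), the second satisfies
$$
\langle S_0\cdot S_x\rangle'\le2T^c(0,x)+m'^2+Ct\sum_zT'(0,z)K(z-x).
$$
Therefore
$$
m^2-m'^2\le o(t)+Ct\sum_z\big(K(z)+T'(0,z)\big)K(z-x).
$$

Average over $x\in\Lambda_R$, and apply the Cauchy–Schwarz inequality with (F3). We obtain
$$
\limsup_{t\downarrow0}\frac{m^2-m'^2}t\le C\big\|K*1_{\Lambda_R}/|\Lambda_R|\big\|_2 .
$$
The right side tends to zero as $R\to\infty$, because $K\in\ell^2$. This proves (5.5). ∎

### 5.4. Proof of Theorem 2.1

Put $v_n=x_nn^{-1/4}$, and let $\ell=n^{1/d}$. Then $v_n\to0$ and $\ell v_n^2\to\infty$. At $\beta=\beta_c$, (F1) gives
$$
\int_0^h\sum_{x\in\Lambda}M^{\beta_c,s}_{1_\Lambda}(x)\,ds\le\log E\exp\Big(h\sum_{x\in\Lambda}\cos\theta_x\Big)\le n\int_0^hm(\beta_c,s)\,ds .
$$

A path from $x$ that leaves $\Lambda$ has at least $\operatorname{dist}(x,\Lambda^c)$ steps. By (4.6) and (4.9), at field $s$,
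$$
0\le m-M_{1_\Lambda}(x)\le\frac{Cm\,(m/s)}{\operatorname{dist}(x,\Lambda^c)} .
$$
For $s\ge\delta v_n^3$, Theorem 1.1 gives $m/s\le C_\delta v_n^{-2}=o(\ell)$. So the average of $M_{1_\Lambda}(x)$ over $\Lambda$ is $(1-o(1))m$ in this range.

Take $h=|\eta|v_n^3$ with $\eta\in\mathbb R^2$, and let $\delta\to0$ after $n\to\infty$. Rotation invariance and Theorem 1.1 yield
$$
x_n^{-4}\log E\exp(x_n^3\,\eta\cdot W)\to\int_0^{|\eta|}(s/B)^{1/3}ds=\max_{v\in\mathbb R^2}\{\eta\cdot v-B|v|^4/4\}.
$$
The limit is finite and differentiable everywhere. The Gärtner–Ellis theorem [Dembo and Zeitouni (1998), Theorem 2.3.6] gives the result. ∎

### 5.5. Proof of Theorem 3.1

The formula for $\chi$ is (5.1). The two formulas for the magnetization follow from Theorem 1.1, by taking $t=0$ and by letting $h\downarrow0$.

Finally, $e(\beta,0)$ is a subgradient of the convex function $\psi(\cdot,0)$. By Theorem 1.2,
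$$
\psi(\beta_c+t,0)=\psi(\beta_c,0)+e_ct+\tfrac12C_0t^2+\frac{A^2}{4B}t_+^2+o(t^2).
$$
Comparing the subgradient with the difference quotients at $(1\pm\delta)t$, and letting $\delta\to0$, gives the expansion of the energy. ∎
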